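\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{exmp}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbf{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fX}{\mathfrak{X}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}

\title{Ideals Defining Nilpotent Orbit Closures in All Lie Types}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

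\begin{abstract}
For every nilpotent orbit in a complex semisimple Lie algebra, we describe
the radical ideal of its closure and the coordinate ring of its normalization
in terms of its Springer representation and explicit vanishing conditions on
two copies of a Cartan subalgebra. The description is uniform, and it includes
the exceptional types and the closures that are not normal.
\end{abstract}

\maketitle

\section{Introduction}

Let $\fg$ be a complex semisimple Lie algebra and $\cO\subset\fg$ a nilpotent
orbit. We study the radical ideal $J_\cO$ of the closure $\overline{\cO}$.
For the regular orbit, Kostant \cite{K} proved that $J_\cO$ is generated by
invariants. For $n\times n$ matrices, De Concini and Procesi \cite{DP} and
Tanisaki \cite{T} connected the restriction of $J_\cO$ to the diagonal with
Springer representations. Weyman \cite{W} then found generators of $J_\cO$,
and Huang \cite{H} determined which of them are needed. Results that cover the
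exceptional types have concerned particular orbits. Broer \cite{B} treated the
subregular orbit, and Johnson and Sommers \cite{JS} treated the Richardson
orbits attached to sets of orthogonal short simple roots. Two difficulties
arise in general: an orbit need not be Richardson, and its closure need not be
normal.

In this paper we describe $J_\cO$ for all $\fg$ and all $\cO$. Let $\ft$ be a
Cartan subalgebra. To each representation $V$ we attach an explicit module
$R_V$ of polynomial maps from $\ft\times\ft$ to the zero weight space of $V$.
Let $p$ be a nonzero polynomial in the lowest degree copy of the Springer
representation of $\cO$ in $\C[\ft]$. Theorem~\ref{thm:main} says that an
equivariant polynomial map $f\colon\fg\to V$ vanishes on $\overline{\cO}$
exactly when
\[
p(y)f(x)\in x_1R_V+\dots+x_\ell R_V .
\]
The orbit enters only through $p$. The theorem also describes the
normalization and gives a criterion for normality. As a consequence, equations
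can be transferred between representations, and between Lie algebras with the
same Weyl group (Corollary~\ref{cor:transfer}).

This falls short of extending the theorems of Weyman and Huang to all types.
We characterize the whole ideal, one isotypic component at a time, but we do
not obtain a closed list of generators or decide which are minimal.

The closest earlier work is Ginzburg's paper \cite{G} on the isospectral
commuting variety, which builds on Hotta and Kashiwara \cite{HK}. His main
theorem is the deep input of our proof. The idea of finding a one-variable
object in the lowest degree part of a two-variable one comes from the work of
Garsia and Haiman \cite{GH}. Proposition~\ref{prop:restriction} is a
two-variable form of the restriction theorem of Khoroshkin, Nazarov and
Vinberg \cite{KNV}; a related statement for small representations is in
\cite{G}.

Section~\ref{sec:prelim} fixes notation and states the results that we quote.
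Section~\ref{sec:main} contains the main theorem, examples and the proof.

\section{Preliminaries and Notations}\label{sec:prelim}

\subsection{Nilpotent Orbit Closures}

Let $G$ be the adjoint group of $\fg$. Fix a maximal torus $T$ with Lie
algebra $\ft$, let $\ell=\dim\ft$, and let $W$ be the Weyl group. We identify
$\fg$ and $\ft$ with their duals by the Killing form, and we put $A=\C[\fg]$.
The ring $\C[\cO]$ of regular functions on the orbit is the normalization of
$\C[\overline{\cO}]=A/J_\cO$.

Let $V$ be a finite dimensional representation of $G$. A \emph{covariant} of
type $V$ is an equivariant polynomial map $\fg\to V$, that is, an element of
$(A\otimes V)^G$. The ideal $J_\cO$ is spanned by the coordinates of the
covariants that vanish on $\cO$.

We write $\sigma_\cO$ for the Springer representation attached to $\cO$ and
the trivial local system. Our convention is that the regular orbit gives the
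trivial representation. Put
\[
a(\cO)=\tfrac12(\dim\fg-\ell-\dim\cO).
\]
By \cite{BM}, the lowest degree in which $\sigma_\cO$ occurs in $\C[\ft]$ is
$a(\cO)$, and it occurs once in that degree. We denote this copy by $P_\cO$.

Points of $\ft\times\ft$ are written $(x,y)$, and
$\C[x,y]=\C[\ft\times\ft]$. Let $\fm=(x_1,\dots,x_\ell)$ be the ideal of
$0\times\ft$. For a root $\alpha$ let $\fp_\alpha=(\alpha(x),\alpha(y))$.
A numerical subscript on a graded object refers to the degree in $y$.

Each root $\alpha$ determines a subalgebra $\mathfrak{sl}_2$ of $\fg$. Let
$V^T[\alpha,k]$ be the intersection of the zero weight space $V^T$ with the
sum of the irreducible $\mathfrak{sl}_2$-submodules of $V$ of dimension
$2k+1$. Then $V^T=\bigoplus_{k\ge0}V^T[\alpha,k]$. For
$F\in V^T\otimes\C[x,y]$, let $F_{\alpha,k}$ be the corresponding components.
We define
\begin{equation}\label{eqn:RV}
R_V=\{F\in V^T\otimes\C[x,y]\mid F_{\alpha,k}\in V^T\otimes\fp_\alpha^k
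\text{ for all }\alpha\text{ and }k\}.
\end{equation}
This is a bigraded $\C[x,y]$-module. The group $W$ acts on it by
$(wF)(x,y)=wF(w^{-1}x,w^{-1}y)$.

\subsection{Geometric Methods for Calculating Ideals}

The \emph{isospectral commuting variety} is the reduced variety
\[
\fX=\{(u,v,x,y)\in\fg^2\times\ft^2\mid [u,v]=0,\ (u_s,v_s)
\text{ is $G$-conjugate to }(x,y)\},
\]
where $u_s$ and $v_s$ are the semisimple parts. It is irreducible of dimension
$\dim\fg+\ell$; see \cite{G}. Let $R$ be the coordinate ring of its
normalization. The group $G$ acts on $(u,v)$ and $W$ acts on $(x,y)$. We grade
$R$ by giving $v,y$ degree one and $u,x$ degree zero. It is an $A$-algebra
through $u$.

Let $\widetilde{\fg}=G\times^B\mathfrak b$, where $B\supset T$ is a Borel
subgroup. The natural projective map $\widetilde{\fg}\to\fg\times\ft$ is a
small resolution of the normal variety $\fg\times_{\ft/W}\ft$. The
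$\mathcal D$-module direct image $\cM$ of the structure sheaf is therefore
simple, and it underlies a polarizable pure Hodge module. By \cite{HK} it is
the Harish-Chandra module. We identify $T^*(\fg\times\ft)$ with
$\fg^2\times\ft^2$, with base coordinates $(u,x)$ and with signs as in
\cite{G}. The following is Ginzburg's main theorem.

\begin{thm}[\cite{G}]\label{thm:ginzburg}
The ring $R$ is Cohen--Macaulay. For the Hodge filtration on $\cM$ there is an
isomorphism $\gr\cM\cong R$ of $\C[\fg^2\times\ft^2]$-modules.
\end{thm}

Let $\cL_\cO$ be the intersection cohomology $\mathcal D$-module of
$\overline{\cO}$ on $\fg$, with its Hodge filtration. The fibre of
$\widetilde{\fg}\to\ft$ over $0$ is the Springer resolution. Let $\cS$ be the
direct image on $\fg$ of its structure sheaf.

\begin{thm}[\cite{BM,HK}]\label{thm:springer}
The action of $W$ on $\fg\times_{\ft/W}\ft$ makes $\cM$ equivariant, and by
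base change it induces an action on $\cS$. Under this action
$\cS=\bigoplus_\sigma\sigma\otimes\cL_\sigma$, where $\sigma$ runs over the
irreducible representations of $W$ and the $\cL_\sigma$ are pairwise
nonisomorphic simple modules. We have $\cL_{\sigma_\cO}=\cL_\cO$. Only the
summand with $\sigma$ trivial has the whole nilpotent cone as its support.
\end{thm}

We use three facts about polarizable pure Hodge modules \cite{S1,S2}.

\begin{enumerate}
\item[(H1)] Suppose that a smooth hypersurface $t=0$ is non-characteristic for
such a module $M$. Then $M/tM$, with the induced filtration, is again such a
module, up to a shift of the filtration. (It is the module of nearby cycles,
and the monodromy is trivial.)
\item[(H2)] Such a module is a direct sum of modules with strict support. Each
summand is the unique extension of a polarizable variation of Hodge structure
on a dense open subset of its support.
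\item[(H3)] Let $Z$ be an irreducible closed subvariety of an affine space and
$\pi\colon Y\to Z$ a resolution. The lowest nonzero piece of the Hodge
filtration on the intersection cohomology module of $Z$ is isomorphic to
$\pi_*\omega_Y$.
\end{enumerate}

Finally we need the theorem of Hinich and Panyushev.

\begin{thm}[\cite{Hi,P}]\label{thm:hp}
The normalization of $\overline{\cO}$ has rational singularities and trivial
canonical sheaf. Hence $\Gamma(Y,\omega_Y)\cong\C[\cO]$ as an $A$-module, for
every resolution $Y\to\overline{\cO}$.
\end{thm}

\section{Proof of Main Theorem}\label{sec:main}

We begin with two lemmas on the local structure of $\fX$. For a Levi subgroup
$L\supset T$, let $\fX_L\subset\fl^2\times\ft^2$ be its isospectral commuting
variety. Let $\Omega_L\subset\ft^2$ be the open set on which no root outside
$L$ vanishes at both $x$ and $y$. A vertical bar denotes the part of a variety
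that lies over a given open set.

\begin{lem}\label{lem:levi}
The action map $G\times^L(\fX_L|\Omega_L)\to\fX|\Omega_L$ is an isomorphism.
\end{lem}

\begin{proof}
For $(x,y)\in\Omega_L$, the centralizer of $(x,y)$ in $G$ is a Levi subgroup
contained in $L$. A point of $\fX$ over $(x,y)$ can be conjugated so that
$(u_s,v_s)=(x,y)$, and then $u,v\in\fl$. So the map is surjective. Suppose that
$g\in G$ takes one point of $\fX_L$ over $(x,y)$ to another. After conjugating
each of them by $L$, we may assume that both have semisimple part $(x,y)$.
Then $g$ centralizes $(x,y)$, so $g\in L$. Thus the map is bijective.

Let $\ft_L\subset\ft$ be the open set on which no root outside $L$ vanishes.
The same argument shows that
\[
G\times^L\bigl((\fl\times_{\ft/W_L}\ft)|\ft_L\bigr)\longrightarrow
(\fg\times_{\ft/W}\ft)|\ft_L
\]
is bijective. Its target is normal, so it is an isomorphism. This gives an
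equivariant morphism $q$ from the target to $G/L$.

The set $\Omega_L$ is covered by the open sets $\{x+cy\in\ft_L\}$ with
$c\in\C$. Over such a set, $(u,v,x,y)\mapsto q(u+cv,x+cy)$ is an equivariant
morphism from $\fX$ to $G/L$. Hence this part of $\fX$ is $G\times^LZ$, where
$Z$ is the fibre over the base point. The scheme $Z$ is reduced because $\fX$
is, and by the first paragraph it has the same points as $\fX_L$ over this
open set. So the two coincide.
\end{proof}

\begin{lem}\label{lem:rankone}
Let $L$ be the Levi subgroup with roots $\pm\alpha$. Then $\fX_L$ is normal.
Restriction to the points $(x,y,x,y)$ identifies $(\C[\fX_L]\otimes V)^L$ with
$\bigoplus_kV^T[\alpha,k]\otimes\fp_\alpha^k$.
\end{lem}

\begin{proof}
We have $\fX_L=\mathfrak z^2\times\fX'$, where $\mathfrak z$ is the centre of
$\fl$ and $\fX'$ is the isospectral commuting variety of $\mathfrak{sl}_2$.
Let $h$ be the coroot and $Q\subset\mathfrak{sl}_2$ its orbit, an affine
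quadric. Then $\fX'$ is the closure of
$\{(sz,tz,sh,th)\mid z\in Q,\ s,t\in\C\}$. It is the cone over the Segre
product of $\mathbf P^1$ and a smooth quadric surface, so it is normal.

The part of $\C[\fX']$ of total degree $d$ is the tensor product of the forms
of degree $d$ in $s,t$ with the functions of degree at most $d$ on $Q$. The
latter space is the sum of the irreducible representations of dimensions
$1,3,\dots,2d+1$, each taken once. So the irreducible representation of
dimension $2k+1$ occurs with multiplicity space $(s,t)^k$. Evaluation at $h$
identifies the $L$-equivariant maps $Q\to V$ with $V^T$, and $s,t$ are nonzero
multiples of $\alpha(x),\alpha(y)$. The lemma follows.
\end{proof}

Here is the main theorem.

\begin{thm}\label{thm:main}
Let $\cO$ be any nilpotent orbit in $\fg$. Let $a=a(\cO)$ and let
$p\in P_\cO$ be nonzero.
\begin{enumerate}
\item A covariant $f$ of type $V$ vanishes on $\overline{\cO}$ if and only if
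\[
p(y)f(x)\in\fm R_V .
\]
\item There is an isomorphism, natural in $V$,
\[
(\C[\cO]\otimes V)^G\cong\Hom_W\bigl(P_\cO,(R_V/\fm R_V)_a\bigr).
\]
It sends the restriction of a covariant $f$ to the map $p'\mapsto p'(y)f(x)$.
\item The closure $\overline{\cO}$ is normal if and only if, for every $V$, the
$\sigma_\cO$-isotypic part of $(R_V/\fm R_V)_a$ is spanned by the classes of
$p'(y)f(x)$, with $p'\in P_\cO$ and $f$ a covariant of type $V$.
\end{enumerate}
\end{thm}

\begin{exmp}
Let $\fg=\mathfrak{sl}_n$ and $V=\operatorname{End}(\C^n)$. Then $R_V$ is the
ring of tuples $(F_1,\dots,F_n)$ with $F_i-F_j\in(x_i-x_j,y_i-y_j)$. It
contains $\mathbf x=(x_1,\dots,x_n)$ and $\mathbf y=(y_1,\dots,y_n)$.

Let $\cO$ have Jordan type $\mu$. Split $\{1,\dots,n\}$ into sets
$I_1,\dots,I_{\mu_1}$ whose sizes are the column lengths of $\mu$, and let
$\Delta_b$ be the Vandermonde determinant of the $y_i$ with $i\in I_b$. We may
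take $p=\prod_b\Delta_b$. By Cramer's rule there is a one-variable polynomial
$g_b$, with coefficients in $\fm$, such that $g_b(y_i)=\Delta_bx_i$ for
$i\in I_b$. Therefore
\[
\prod_{b=1}^{\mu_1}\bigl(\Delta_b\mathbf x-g_b(\mathbf y)\bigr)=0
\quad\text{in }R_V .
\]
Expanding gives $p\,\mathbf x^{\mu_1}\in\fm R_V$. This is the equation
$u^{\mu_1}=0$.
\end{exmp}

\begin{exmp}
Let $\cO$ be the orbit of dimension $8$ in type $G_2$. Then $a=2$, and
$\sigma_\cO$ is the two-dimensional irreducible representation other than
$\ft$. Let $V$ have dimension $7$. The line $V^T$ carries the character
$\epsilon$ that is $-1$ on reflections in short roots and $1$ on reflections
in long roots, and
\[
R_V=\epsilon\otimes\bigcap_{\alpha\text{ short}}\fp_\alpha .
\]
For a linear form $\xi$, the polynomial $\xi(y)\det(x,y)$ lies in $R_V$. These
polynomials span $\ft\otimes\det\otimes\epsilon\cong\sigma_\cO$ in bidegree
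$(1,2)$. An element of $R_V$ that depends on $x$ alone, or on $y$ alone, is
divisible by the product of the three positive short roots. So $R_V$ vanishes
in bidegree $(0,2)$, and our copy of $\sigma_\cO$ survives modulo $\fm R_V$.
For the same reason every covariant of type $V$ has degree at least $3$. By
part (3), $\overline{\cO}$ is not normal. This recovers a result of Levasseur
and Smith \cite{LS}.
\end{exmp}

The theorem follows from two propositions. The first identifies the modules
\eqref{eqn:RV} geometrically.

\begin{prop}\label{prop:restriction}
Restriction to the points $(x,y,x,y)$ with $(x,y)\in\Omega_T$ gives an
isomorphism $(R\otimes V)^G\cong R_V$. It is compatible with the grading and
with the actions of $\C[x,y]$ and $W$.
\end{prop}

\begin{proof}
Let $\Omega$ be the union of the $\Omega_L$ over the Levi subgroups
$L\supset T$ of semisimple rank one. By Lemmas~\ref{lem:levi} and
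\ref{lem:rankone}, $\fX|\Omega$ is normal. We claim that its complement in
$\fX$ has codimension at least two.

Consider the points of $\fX$ at which the centralizer of $(x,y)$ is a given
Levi subgroup $L$, of semisimple rank $k$. Such a point is $G$-conjugate to
$(x+u',y+v',x,y)$, where $u',v'$ are commuting nilpotent elements of
$[\fl,\fl]$. The commuting pairs in $[\fl,\fl]$ with nilpotent first entry form
the union of the conormal bundles of finitely many orbits, so they have
dimension $\dim[\fl,\fl]$. The points in question therefore form a set of
dimension at most
\[
\dim G/L+2(\ell-k)+\dim[\fl,\fl]=\dim\fX-k .
\]
Outside $\Omega$ we have $k\ge2$, which proves the claim. Hence $R$ is the
ring of regular functions on $\fX|\Omega$.

By Lemma~\ref{lem:levi}, $\fX|\Omega_T=G/T\times\Omega_T$. An equivariant map
from this variety to $V$ is the same as a map $F\colon\Omega_T\to V^T$. Such an
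$F$ is polynomial, because the complement of $\Omega_T$ has codimension two.
Let $L$ have roots $\pm\alpha$. By the two lemmas, the map extends over
$\fX|\Omega_L$ exactly when each $F_{\alpha,k}$ lies in
$V^T\otimes\fp_\alpha^k$ locally on $\Omega_L$. The ideal $\fp_\alpha^k$ is
primary for $k\ge1$, and $\Omega_L$ meets its zero set. So this is the
condition in \eqref{eqn:RV}. The compatibilities can be read off on
$G/T\times\Omega_T$.
\end{proof}

The second proposition finds every ring $\C[\cO]$ inside one quotient of $R$.

\begin{prop}\label{prop:lowest}
The lowest degree in which $\sigma_\cO$ occurs in $R/\fm R$ is $a(\cO)$. The
$\sigma_\cO$-isotypic part in that degree is isomorphic to
$P_\cO\otimes\C[\cO]$ as a $G\times W$-equivariant $A$-module. Under this
isomorphism $p\otimes1$ corresponds to the class of $p(y)$.
\end{prop}

\begin{proof}
We use the following observation twice. Let $D$ be the normalization of the
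coordinate ring $D'$ of an irreducible cone. Every $D'$-linear automorphism of
$D$ is multiplication by a unit of $D$, hence by a scalar. So two actions of a
group on the module $D$, both compatible with a given action on $D'$, differ by
a character.

\emph{Step 1: equivariance.} The Hodge filtration on $\cM$ is canonical, so it
is stable under $G\times W$. By the observation, the isomorphism of
Theorem~\ref{thm:ginzburg} is $G$-equivariant, respects the grading up to a
shift, and is $W$-equivariant up to a character $\chi$. We reindex the
filtration to remove the shift.

\emph{Step 2: restriction to $x=0$.} The characteristic variety of $\cM$ is
$\fX$. A point of $\fX$ with $v=0$ has $y=0$. Hence $\fg\times0$ is
non-characteristic for $\cM$. For the same reason, each hypersurface $x_{i+1}=0$
is non-characteristic for the restriction of $\cM$ to $x_1=\dots=x_i=0$.
Applying (H1) $\ell$ times shows that $\cM/\fm\cM$, with the induced
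filtration, underlies a polarizable pure Hodge module on $\fg$. By base change
its underlying $\mathcal D$-module is $\cS$.

The locus $x=0$ in $\fX$ is finite over the union of the conormal bundles of
the nilpotent orbits, so it has dimension $\dim\fg=\dim R-\ell$. Since $R$ is
Cohen--Macaulay, $x_1,\dots,x_\ell$ is a regular sequence on $R\cong\gr\cM$.
Passing to the associated graded module therefore commutes with dividing by
each $x_i$ in turn, and
\begin{equation}\label{eqn:gr}
\gr\cS\cong R/\fm R .
\end{equation}

The degree zero part $R_0$ is a finite extension of
$\C[\fg\times_{\ft/W}\ft]$. So the element $1\in R/\fm R$ generates an
$A$-module whose support is the whole nilpotent cone. This element is
$W$-invariant. The last assertion of Theorem~\ref{thm:springer} now forces
$\chi=1$. Thus \eqref{eqn:gr} is $G\times W$-equivariant.

\emph{Step 3: the lowest Hodge piece.} By Theorem~\ref{thm:springer}, the
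$\sigma_\cO$-isotypic part of $\cS$ is $\sigma_\cO\otimes\cL_\cO$, and this is
also the $\cL_\cO$-isotypic part. Consider the summand of the Hodge module
$\cS$ with strict support $\overline{\cO}$. It comes from a variation of Hodge
structure with finite monodromy. The monodromy invariants form a constant
direct summand $H$ of this variation. By (H2), our isotypic part is
$H\otimes\cL_\cO$ with the tensor product filtration.

The group $W$ preserves the Hodge filtration of $H$ and acts irreducibly on
$H\cong\sigma_\cO$. So this filtration has a single jump. By (H3),
Theorem~\ref{thm:hp} and \eqref{eqn:gr}, the lowest nonzero graded piece of the
$\sigma_\cO$-isotypic part of $R/\fm R$ is
\[
N\cong\sigma_\cO\otimes\C[\cO].
\]
By the observation, $G$ acts on the second factor in the natural way.

\emph{Step 4: the degree and the element $1$.} We have
$N^G=\sigma_\cO\otimes1$. Proposition~\ref{prop:restriction} for the trivial
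representation gives $R^G=\C[x,y]$, and so $(R/\fm R)^G=\C[y]$. Thus
$\sigma_\cO$ occurs in $\C[y]$ in the degree of $N$ and in no smaller degree.
That degree is therefore $a(\cO)$, and $N^G=P_\cO$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The $x_i$ are $G$-invariant and $G$ is reductive. So
Proposition~\ref{prop:restriction} gives
\[
\bigl((R/\fm R)\otimes V\bigr)^G=R_V/\fm R_V .
\]
Take the part of degree $a$ and apply $\Hom_W(P_\cO,-)$. By
Proposition~\ref{prop:lowest}, the left side becomes $(\C[\cO]\otimes V)^G$.
The isomorphism of that proposition is $A$-linear, so a covariant $f$
corresponds to the map $p'\mapsto p'(y)f(u)$. At the points $(x,y,x,y)$ this is
$p'\mapsto p'(y)f(x)$. This proves (2).

Since $P_\cO$ is irreducible, this $W$-equivariant map is zero exactly when it
kills $p$. This proves (1). Finally, $\overline{\cO}$ is normal exactly when
$(A\otimes V)^G\to(\C[\cO]\otimes V)^G$ is surjective for every $V$. By (2)
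this is the condition in (3).
\end{proof}

The theorem shows that the equations of type $V$ depend only on the $W$-module
$V^T$ and its decompositions along the roots. The next corollary makes this
precise.

\begin{cor}\label{cor:transfer}
Let $\fg$ and $\fg'$ be semisimple Lie algebras, possibly equal, with an
identification of their Weyl groups as reflection groups on $\ft$. Write
$\alpha'$ for a root of $\fg'$ with the same hyperplane as $\alpha$. Let
$\cO\subset\fg$ and $\cO'\subset\fg'$ be nilpotent orbits with
$\sigma_\cO\cong\sigma_{\cO'}$. Let $V,V'$ be representations of the two
adjoint groups, and let $\varphi\colon V^T\to V'^{T'}$ be a $W$-equivariant
linear map with
\[
\varphi\bigl(V^T[\alpha,k]\bigr)\subset\bigoplus_{j\le k}V'^{T'}[\alpha',j]
\quad\text{for all }\alpha\text{ and }k .
\]
If a covariant $f$ of type $V$ vanishes on $\cO$, then $\varphi\circ f|_\ft$
extends to a covariant $\fg'\to V'$ that vanishes on $\cO'$.
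\end{cor}

\begin{proof}
The ring $R_0^W$ is integral over $A$ and lies in
$\C(G/T\times\ft)^W=\C(\fg)$, so it equals $A$. By
Proposition~\ref{prop:restriction}, the restrictions of covariants to $\ft$ are
exactly the elements of $(R_V)_0^W$. This is the theorem of \cite{KNV}, and it
holds for $\fg'$ as well.

The hypothesis on $\varphi$ gives $\varphi(R_V)\subset R_{V'}$. Hence
$\varphi\circ f|_\ft$ extends to a covariant $f'$. Applying $\varphi$ to
$p(y)f(x)\in\fm R_V$ gives $p(y)f'(x)\in\fm R_{V'}$. Since $P_\cO=P_{\cO'}$,
Theorem~\ref{thm:main}(1) shows that $f'$ vanishes on $\cO'$.
\end{proof}

\begin{rmk}
Suppose that $\overline{\cO}$ is normal of dimension $2d$. Its canonical module
is generated by the $d$-th power of the symplectic form, which has degree $d$.
By Theorem~\ref{thm:hp}, $A/J_\cO$ is then Cohen--Macaulay of
Castelnuovo--Mumford regularity $d$. So $J_\cO$ is generated by the covariants
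of degree at most $d+1$ that satisfy the condition of
Theorem~\ref{thm:main}(1). In type $A$, Huang's theorem shows that far fewer
are needed. Finding a minimal generating set in the exceptional types is left
open here.
\end{rmk}

\end{document}
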